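\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{ass}[prop]{Hypothesis}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\hR{\widehat R}
\def\bchi{\bar\chi}
\def\one{{\bf 1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}

\begin{document}

\title[Parisi's order parameter from the dynamics]
{Parisi's order parameter from the dynamics of\\ spherical spin glasses with magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dynamical mean field equations of spherical mixed $p$-spin models in a magnetic field, for the mixtures whose glass phase has full replica symmetry breaking. We prove that, once detailed balance is broken by a non-reciprocal force, the equations have a stationary solution at every temperature and field. As this force is switched off, the fluctuation-dissipation ratio of every stationary solution converges to Parisi's order parameter. In the glass phase this gives a continuum of effective temperatures on infinitely separated time scales. Neither ultrametricity nor local equilibrium is assumed.

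For the undriven quench we prove a conditional version: if the fluctuation-dissipation ratio has a limit and the initial condition is forgotten, then the limit is again Parisi's order parameter.
\end{abstract}

\maketitle

\section{Introduction}

Parisi's order parameter describes equilibrium states that a large spin glass never has time to visit. A central claim of the physics literature is that, when replica symmetry is broken continuously, it can nevertheless be measured dynamically, as the ratio of response to fluctuation. We derive this relation from the dynamical equations of the spherical model.

Let $H$ be the centered Gaussian polynomial on $\R^N$ with covariance $\E H({\bf x})H({\bf y})=N\xi({\bf x}\cdot{\bf y}/N)$, where
$$\xi(c)=\sum_{p=2}^m\gamma_p^2c^p .$$
The Gibbs measure in a field $h\ge0$ has density proportional to $\exp(H({\bf x})+h\sum_ix^i)$ on the sphere of radius $\sqrt N$. The inverse temperature is included in $\xi$ and $h$. Start the Langevin dynamics from a random configuration. As $N\to\infty$, its correlation $C$ and response $R$ solve, for $s\ge t\ge0$,
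\begin{align}
\partial_sR(s,t)&=-\mu(s)R(s,t)+\int_t^s\Sigma(s,u)R(u,t)\,du,\label{eqR}\\
\partial_sC(s,t)&=-\mu(s)C(s,t)+\int_0^s\Sigma(s,u)C(u,t)\,du+\int_0^t[\xi'(C(s,u))+h^2]R(t,u)\,du,\label{eqC}\\
\mu(s)&=1+\int_0^s[\psi(C(s,u))+h^2]R(s,u)\,du.\label{eqmu}
\end{align}
Here $\Sigma=\xi''(C)R$, $\psi(c)=\xi'(c)+c\xi''(c)$, $C$ is symmetric and $C(t,t)=R(t,t)=1$. The magnetization is $h\int_0^tR(t,u)du$. These equations go back to \cite{CHS,CK1}. They were proved in \cite{BDG2,DGM} for $h=0$ and by Zamfir \cite{Z} for $h>0$. They are the equations of \cite[Theorem 2.3]{Z} with zero initial magnetization, after rescaling time by $2$, writing $\xi=4\beta^2\nu$, and doubling the field.

In equilibrium the fluctuation-dissipation theorem (FDT) reads $R(t,u)=\partial_uC(t,u)$. Out of equilibrium one expects $R=X(C)\partial_uC$, and $1/X$ is called the effective temperature. Following \cite{FMPP}, we encode $X$ in the measure $\rho_t$ on $[0,1]$ given by
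\begin{equation}\label{rhot}
\int f\,d\rho_t=\int_0^tf(C(t,u))R(t,u)\,du .
\end{equation}
This requires no scaling assumption, and the ansatz above corresponds to $\rho_t(dc)\to X(c)dc$.

Cugliandolo and Kurchan \cite{CK2} and Franz and M\'ezard \cite{FM}, following Sompolinsky \cite{So}, predicted that in models with full replica symmetry breaking $X$ is Parisi's function $x$. Their derivations postulate that the initial condition is forgotten, that time scales separate ultrametrically, and that each scale has a single temperature. The recent phase diagram for mixed spherical models in \cite{LCLR} also assumes ultrametricity and local equilibrium. The argument of \cite{FMPP} assumes instead that one-time observables reach their equilibrium values.

A standard way to study the same regime is to drive the system weakly, so that it becomes stationary, and then to remove the drive \cite{Ho,CKLP}. Using a non-reciprocal force of the kind introduced in \cite{CSp}, Berthier, Barrat and Kurchan \cite{BBK} found numerically that Parisi's function and dynamic ultrametricity emerge in this limit.

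The rigorous results on long times cover other regimes. The FDT regime was established for small $\beta$ in \cite{DGM}, and for small $\beta$ and $h$ or small $\beta/h$ in \cite{Z}. The quadratic model is solved in \cite{BDG1}, and a non-reciprocal version of it in \cite{AB}. Sellke \cite{Se} identified the energy reached in pure models as the temperature tends to zero. For the mixtures considered here, Subag \cite{Su} showed that a Hessian-based algorithm reaches the ground state. We know of no previous derivation of Parisi's function from the dynamical equations.

We prove the prediction for weakly driven stationary states, at all temperatures and fields. For the quench we prove it under two hypotheses: that $\rho_t$ converges and that $C(t,0)\to0$. We do not verify these hypotheses, and the second is disputed on numerical grounds (see \cite{Be,FZ} and \cite{LCLR}). We also do not prove that the driven dynamics converges to a stationary state.

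The proof does not resolve the time scales one at a time. Positivity of $R$ implies that the slow part of the response is more spread out than Parisi's, in the convex order. The spherical constraint fixes the integral of one more function, and this function is concave exactly when $(\xi'')^{-1/2}$ is. The two facts together force equality in Jensen's inequality.

\section{Main Results}

Set $\varphi(c)=\xi''(c)^{-1/2}$. Except in Proposition \ref{converse}, we work under the following assumption.

\begin{ass}\label{hyp}
The polynomial $\xi$ has degree at least $3$, $\xi''(0)>0$, and $\varphi$ is concave on $[0,1]$.
\end{ass}

This is the usual condition for full replica symmetry breaking, and it does not depend on the temperature. It holds, for example, for $\xi(c)=\beta^2(c^2+\epsilon c^4)$ with $0<\epsilon\le1/12$. Since $\xi$ is a polynomial, it implies $\varphi'<0$ on $(0,1]$, and $\varphi''<0$ outside a finite set.

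Let $\Phi(c)=\min\{\varphi(c),1-c\}$. By concavity there is $q_1\in[0,1)$ such that $\varphi(c)<1-c$ on $[0,q_1)$ and $\varphi(c)>1-c$ on $(q_1,1]$. The function $c/\Phi(c)^2-\xi'(c)$ increases strictly from $0$ to $\infty$ on $[0,1)$, because $\Phi^{-2}\ge\xi''$ and $\Phi$ decreases. Hence there is a unique $q_0\in[0,1)$ with
\begin{equation}\label{q0}
q_0=\Phi(q_0)^2\,[\xi'(q_0)+h^2].
\end{equation}
Define
\begin{equation}\label{parisi}
\rho_P(dc)=x_P(c)\,dc,\qquad x_P(c)=-\Phi'(c)\one_{c\ge q_0}.
\end{equation}
If $q_0\ge q_1$, then $x_P=\one_{[q_0,1]}$, which is the replica symmetric phase. Otherwise $x_P$ equals $\xi'''/(2(\xi'')^{3/2})$ on $[q_0,q_1)$ and $1$ on $[q_1,1]$.

The function $x_P$ is Parisi's order parameter, that is, the minimizer of the Crisanti--Sommers functional \cite{CSo}. Indeed, by \cite{T}, the distribution function $x$ of a probability measure on $[0,1)$ is the minimizer if and only if this measure is carried by the maximizers of $c\mapsto\int_0^cF$, where
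\begin{equation}\label{kkt}
F(c)=\xi'(c)+h^2-\int_0^c\frac{ds}{\hat x(s)^2},\qquad \hat x(s)=\int_s^1x.
\end{equation}
For $x_P$ we have $\hat x(s)=\Phi(s\vee q_0)$, so $F$ is non-increasing and vanishes on $[q_0,q_0\vee q_1]$.

To drive the system, fix $\eta\in(0,1)$ and replace the force $\nabla H$ by $\sqrt\eta\,\nabla H+\sqrt{1-\eta}\,{\bf f}$. The coordinates of ${\bf f}$ are independent Gaussian fields with covariance $\xi'({\bf x}\cdot{\bf y}/N)$. In the dynamical equations this multiplies $\Sigma$ by $\eta$ \cite{CSp,CKLP}. We take the time translation invariant form of the resulting equations as our definition.

A {\em steady state} is a triple $(R,C,\mu)$, where $R:\R_+\to\R_+$ is continuously differentiable and integrable, $C:\R\to[0,1]$ is continuous and non-negative definite, $\mu\in\R$, $R(0)=C(0)=1$, and
\begin{align}
R'(\tau)&=-\mu R(\tau)+\int_0^\tau\Sigma(v)R(\tau-v)\,dv,\qquad \Sigma=\eta\,\xi''(C)R,\label{ssR}\\
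C(\tau)&=2\int_0^\infty R(|\tau|+b)R(b)\,db+\int_0^\infty\!\!\int_0^\infty R(a)R(b)[\xi'(C(\tau-a+b))+h^2]\,da\,db.\label{ssC}
\end{align}
No monotonicity or decay of $C$ is assumed. For a steady state we write
$$\chi(\tau)=\int_0^\tau R,\qquad\bchi=\chi(\infty),\qquad\int f\,d\rho=\int_0^\infty f(C(\tau))R(\tau)\,d\tau .$$
Since $R(\tau)\ge e^{-\mu\tau}$, the function $\chi$ has an inverse $\tau(y)$, defined for $0\le y<\bchi$.

\begin{theo}\label{exist}
For every $h\ge0$ and $\eta\in(0,1)$ there exists a steady state.
\end{theo}

\begin{theo}\label{main}
Fix $h\ge0$ and choose any steady state for each $\eta\in(0,1)$. Then, as $\eta\uparrow1$:
\begin{itemize}
\item[(a)] $\rho$ converges weakly to $\rho_P$.
\item[(b)] $\displaystyle\int_0^\infty|\chi(\tau)-\Phi(C(\tau))|\,R(\tau)\,d\tau\to0$.
\item[(c)] If $q_0<q_1$, then $\tau(y')/\tau(y)\to\infty$ whenever $1-q_1<y<y'<\Phi(q_0)$.
\end{itemize}
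\end{theo}

Part (a) states that $X=x_P$. In particular, the magnetization $h\bchi$ and the energy $\sqrt\eta\int\xi'd\rho$ converge to their equilibrium values $h\Phi(q_0)$ and $\int\xi'd\rho_P$. Moreover, FDT holds in the limit exactly when $\xi''(q_0)(1-q_0)^2\le1$, which is the de Almeida--Thouless condition. Part (b) identifies the plot of integrated response against correlation. Part (c) is dynamic ultrametricity: in the glass phase, every level of the response has its own time scale.

For the undriven equations we have the following.

\begin{theo}\label{quench}
Let $(R,C)$ solve \eqref{eqR}--\eqref{eqmu}, with $h\ge0$. If $\rho_t$ converges weakly as $t\to\infty$ and $C(t,0)\to0$, then the limit is $\rho_P$.
\end{theo}

Thus a quench whose fluctuation-dissipation ratio converges either displays Parisi's order parameter or retains memory of its initial condition.

Finally, some assumption of continuous replica symmetry breaking is necessary.

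\begin{prop}\label{converse}
Let $\xi$ be any mixture, and let $x$ be the distribution function of its Parisi measure. If $\rho(dc)\to x(c)dc$ along a sequence of steady states with $\eta\uparrow1$, then the support of the Parisi measure is an interval or a point.
\end{prop}

Section \ref{sec-comp} contains the comparison principle behind Theorems \ref{main} and \ref{quench}. Theorem \ref{main} and Proposition \ref{converse} are proved in Section \ref{sec-ss}, Theorem \ref{exist} in Section \ref{sec-ex}, and Theorem \ref{quench} in Section \ref{sec-q}. Throughout, $K$ denotes a finite constant whose value may change, and
$$g(c)=\frac1{1-c}+\xi'(1)-\xi'(c).$$

\section{A Comparison Principle}\label{sec-comp}

\begin{prop}\label{comp}
Let $\rho$ be a finite positive measure on $[0,1]$ with total mass $\bchi$. Suppose that for some $\mu\in\R$ and $q\in[0,1)$:
\begin{itemize}
\item[(i)] $\rho=\one_{(q,1]}dc+\rho'$, with $\rho'\ge0$ carried by $[0,q]$. Also $\mu=g(q)$ and $\varphi(q)\ge1-q$.
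\item[(ii)] $\mu=1+\int(\psi+h^2)\,d\rho=1/\bchi+\int\xi''d\rho$.
\item[(iii)] $\mu\le1/y+vy+\int(\xi''-v)_+d\rho$ for all $0<y<\bchi$ and $v\ge0$.
\item[(iv)] $\bchi\le\varphi(0)$, and $\bchi^2[\xi'(c)+h^2]\le c$ for some $c\in[0,1]$.
\end{itemize}
Then $\rho=\rho_P$ and $q=q_0\vee q_1$.
\end{prop}

\pf{Proposition \ref{comp}} Put $y_q=1-q$. Since $\psi=(c\xi')'$, conditions (i) and (ii) give
\begin{equation}\label{sum}
\int\psi\,d\rho'+h^2\bchi=\frac q{y_q}-y_q\xi'(q),\qquad\int\xi''d\rho'=\frac1{y_q}-\frac1\bchi .
\end{equation}
By (i), $q\ge q_1$ and $\Phi(q)=y_q$. If $\rho'=0$, then $\bchi=y_q$ and the first identity is \eqref{q0}. Hence $q=q_0$ and $\rho=\rho_P$.

Suppose now that $\rho'\ne0$, so that $\bchi>y_q$. For $v\le\xi''(q)$, condition (iii) becomes
\begin{equation}\label{iii}
\frac1{y_q}-\frac1y-v(y-y_q)\le\int(\xi''-v)_+d\rho' .
\end{equation}
Taking $v=\xi''(q)$ and $y\downarrow y_q$ gives $\varphi(q)\le y_q$. Hence $\varphi(q)=1-q$ and $q=q_1$. By (iv) there is $r\in[0,q)$ with $\varphi(r)=\bchi$. Let $\pi(dc)=-\varphi'(c)\one_{[r,q]}dc$.

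The measures $\pi$ and $\rho'$ have the same mass. By \eqref{sum} they also give the same integral to $\xi''=\varphi^{-2}$. We claim that
\begin{equation}\label{order}
G(v):=\int(\xi''-v)_+\,d(\rho'-\pi)\ge0\qquad\text{for all }v.
\end{equation}
If $v=\xi''(c)$ with $c\in(r,q)$, this is \eqref{iii} at $y=\varphi(c)$. If $v\le\xi''(r)$, then $G(v)\ge\int(\xi''-v)\,d(\rho'-\pi)=0$. If $v\ge\xi''(q)$, then $G(v)=0$.

Since $\xi''$ is strictly increasing, we may write $\psi=\Psi\circ\xi''$. For $c>0$,
$$\Psi'(\xi''(c))=c+\frac{2\xi''(c)}{\xi'''(c)}=c-\frac{\varphi(c)}{\varphi'(c)},\qquad\frac d{dc}\Big(c-\frac\varphi{\varphi'}\Big)=\frac{\varphi\varphi''}{(\varphi')^2}.$$
Thus $\Psi''<0$ outside a finite set. Expand $\Psi$ about $\xi''(q)$ by Taylor's formula with integral remainder. Affine functions have the same integral under the two measures, so
\begin{equation}\label{jensen}
\int\psi\,d(\rho'-\pi)=\int_{\xi''(0)}^{\xi''(q)}\Psi''(v)G(v)\,dv\le0 .
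\end{equation}
Equality holds only if $G\equiv0$, that is, only if $\rho'=\pi$.

Now $-\psi\varphi'=(c/\varphi-\xi'\varphi)'$, so
$$\int\psi\,d\pi=\frac q{y_q}-y_q\xi'(q)-\frac r\bchi+\bchi\xi'(r).$$
Set $j(c)=\bchi^2[\xi'(c)+h^2]-c$. Comparing the last display with \eqref{sum} gives
$$\int\psi\,d(\rho'-\pi)=-j(r)/\bchi .$$
The function $j$ is convex and $j'(r)=0$, so $j(r)=\min j\le0$ by (iv). Together with \eqref{jensen}, this yields $j(r)=0$ and $\rho'=\pi$. Finally, $j(r)=0$ is equation \eqref{q0}, so $r=q_0$ and $\rho=\rho_P$.\hfill$\Box$

\section{Steady States}\label{sec-ss}

\subsection{Proof Preliminaries}

For a continuous non-negative definite function $f$, write $f(\tau)=\int e^{i\omega\tau}\nu_f(d\omega)$. Set $\nu=\nu_C$, $\lambda(d\omega)=d\omega/2\pi$ and $\hR(\omega)=\int_0^\infty e^{i\omega\tau}R(\tau)d\tau$. Equations \eqref{ssR} and \eqref{ssC} read
\begin{equation}\label{fourier}
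\hR=\frac1{\mu-i\omega-\widehat\Sigma},\qquad\nu=|\hR|^2\big(2\lambda+\nu_{\xi'(C)}+h^2\delta_0\big).
\end{equation}
Integrating \eqref{ssR} gives
\begin{equation}\label{int}
\mu\chi(\tau)=1-R(\tau)+\int_0^\tau\Sigma(v)\chi(\tau-v)\,dv ,
\end{equation}
and therefore
\begin{equation}\label{ineq}
\mu\le\frac{1-R(\tau)}{\chi(\tau)}+\int_0^\tau\Sigma,\qquad\mu=\frac1\bchi+\int_0^\infty\Sigma .
\end{equation}
Differentiating \eqref{ssC}, we get for $\tau>0$
\begin{equation}\label{diffC}
C'(\tau)=-\mu C(\tau)+\int_0^\infty\Sigma(v)C(\tau-v)\,dv+\int_0^\infty[\xi'(C(\tau+v))+h^2]R(v)\,dv .
\end{equation}
For $\tau<0$ there is an additional term $2R(-\tau)$. Since $C$ is even, $C'(0+)=-1$, that is,
\begin{equation}\label{ssmu}
\mu=1+\int_0^\infty\Sigma\,C+\int_0^\infty[\xi'(C)+h^2]R .
\end{equation}

\begin{lem}\label{apriori}
Every steady state satisfies $\bchi\le\varphi(0)$, and $\bchi^2[\xi'(c)+h^2]\le c$ for $c=\nu(\{0\})$. The quantities $\mu$, $\|R\|_\infty$, $\|R'\|_\infty$, $\|R'\|_1$ and $\|C'\|_\infty$ are bounded in terms of $\xi$ and $h$ only, and $R(\tau)\le K\int_\tau^{\tau+1}R$. The same holds if $\Sigma$ is replaced by $\Sigma\one_{[0,\Theta]}$ in \eqref{ssR}.
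\end{lem}

\pf{Lemma \ref{apriori}} Since $\nu_{\xi'(C)}\ge\xi''(0)\nu$, equation \eqref{fourier} gives $(1-\xi''(0)|\hR|^2)\nu\ge2|\hR|^2\lambda$. The function $\hR$ is continuous and never vanishes, so $\xi''(0)\hR(0)^2\le1$. The second claim follows by taking atoms at $0$ in \eqref{fourier}, because $\nu_{\xi'(C)}(\{0\})\ge\xi'(c)$. Next, \eqref{ssmu} bounds $\mu$, and $R'\ge-\mu R$ gives the bound on $R(\tau)$. The derivatives are then bounded by \eqref{ssR} and \eqref{diffC}.\hfill$\Box$

\medskip
We also need a standard fact about solutions that satisfy FDT (compare \cite[Proposition 1.4]{DGM}).

\begin{lem}\label{plateau}
Suppose that $R=-C'>0$, $C\ge0$ and $R(0)=C(0)=1$, and that \eqref{ssR} holds with $\eta=1$. Then $q=C(\infty)$ satisfies $\mu=g(q)$, $g>\mu$ on $(q,1)$, and $\varphi(q)\ge1-q$.
\end{lem}

\pf{Lemma \ref{plateau}} Here $\chi=1-C$ and $\int_0^\tau\Sigma=\xi'(1)-\xi'(C(\tau))$. So \eqref{ineq} gives $\mu<g(C(\tau))$ and $\mu=g(q)$. Hence $g'(q)=(1-q)^{-2}-\xi''(q)\ge0$.\hfill$\Box$

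\subsection{FDT at Bounded Lags}

The next estimate says that the violation of FDT is controlled by the power of the drive, in the spirit of \cite{CDK,HS}. The symmetrization in its proof is the one used in $H$-theorems for kinetic equations.

\begin{prop}\label{fdt}
Every steady state satisfies $\sup_{\tau>0}|C'(\tau)+R(\tau)|\le K\sqrt{1-\eta}$, where $K$ depends only on $\xi$ and $h$.
\end{prop}

\pf{Proposition \ref{fdt}} Let $A$ and $B$ be the imaginary parts of the Fourier transforms of $R$ and $\xi''(C)R$. Both are odd and $O(1/(1+|\omega|))$, since $R$ and $\xi''(C)R$ are integrable and of bounded variation. Moreover,
$$B=\nu_{\xi''(C)}*A,\qquad A=|\hR|^2(\omega+\eta B).$$
Let $a$ and $d$ be the densities, with respect to $\lambda$, of the absolutely continuous parts of $\nu$ and $\nu_{\xi'(C)}$. Let $\nu_s$ be the singular part of $\nu$. By \eqref{fourier}, $a=|\hR|^2(2+d)$. Put $n=A/a$ and $w=\omega-2n$. Then, almost everywhere,
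\begin{equation}\label{kin}
w=nd-\eta B .
\end{equation}
The function $an^2=|\hR|^2(\omega+\eta B)^2/(2+d)$ is bounded. We test \eqref{kin} against $an$ and against $a\omega$.

{\em Testing against $an$.} Choose a symmetric Lebesgue null set $Z$ that carries the singular parts of all the convolution powers $\nu^{*k}$, $k\ge0$. Take $a$ even and $n$ odd, with $a=n=0$ on $Z$. Fix $p\ge2$. On the hyperplane $\omega_1+\dots+\omega_p=0$, let $\mathfrak m_i$ be the measure $a(\omega_i)\prod_{k\ne i}\nu(d\omega_k)$. It is carried by $\{\omega_i\notin Z\}$. By Fubini's theorem, $\mathfrak m_i$ and $\mathfrak m_k$ agree on $\{\omega_i,\omega_k\notin Z\}$. These measures are therefore restrictions of a single symmetric measure $\mathfrak m$, and
$$0\le\int\Big(\sum_in(\omega_i)\Big)^2d\mathfrak m=p\int an^2\,d\nu^{*(p-1)}-p(p-1)\int A\,(\nu^{*(p-2)}*A)\,d\lambda .$$
Multiplying by $\gamma_p^2$ and summing over $p$ gives $\int AB\,d\lambda\le\int an^2d\,d\lambda$. The right side is non-negative and $\eta<1$, so \eqref{kin} yields
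\begin{equation}\label{test1}
\int awn\,d\lambda\ge0 .
\end{equation}

{\em Testing against $a\omega$.} Let $J=-\int_0^\infty\xi''(C)RC'\,d\tau$, so that $|J|\le K$. By Parseval's identity,
$$\int\omega A\,d\nu_{\xi'(C)}=J=\int\omega B\,d\nu .$$
To justify this, insert a factor $e^{-\epsilon\omega^2}$ and use dominated convergence: $\omega A$, $\omega B$ and $C'$ are bounded. By \eqref{fourier}, the singular part of $\omega A\,\nu_{\xi'(C)}$ is $\omega(\omega+\eta B)\nu_s$. Subtracting $\eta$ times the second integral from the first, we obtain
\begin{equation}\label{test2}
\int aw\omega\,d\lambda+\int\omega^2d\nu_s=(1-\eta)J .
\end{equation}

Since $w^2=w\omega-2wn$, estimates \eqref{test1} and \eqref{test2} give
$$\int aw^2d\lambda+\int\omega^2d\nu_s\le K(1-\eta).$$
As $\nu$ is a probability measure, the Cauchy--Schwarz inequality bounds the total variation of $\omega\nu-2A\lambda=aw\lambda+\omega\nu_s$ by $K\sqrt{1-\eta}$. The sine transform of this measure is $-C'(\tau)-R(\tau)$ for $\tau>0$.\hfill$\Box$

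\subsection{The Limit of Vanishing Drive}

\pf{Theorem \ref{main}} By Lemma \ref{apriori}, every sequence $\eta\uparrow1$ has a subsequence along which $(R,C)\to(R_*,C_*)$ locally uniformly, $\mu\to\mu_*$, and $\rho\to\rho_*$ weakly. It suffices to prove (a)--(c) along such a subsequence.

We check the conditions of Proposition \ref{comp} for $\rho_*$. Condition (ii) follows from \eqref{ineq} and \eqref{ssmu}, and (iv) follows from Lemma \ref{apriori}. For (iii), use \eqref{ineq} at $\tau=\tau(y)$ together with
\begin{equation}\label{rearr}
\int_0^{\tau(y)}\xi''(C)R\le vy+\int(\xi''-v)_+d\rho .
\end{equation}

For (i), Proposition \ref{fdt} gives $R_*=-C_*'$, so Lemma \ref{plateau} applies with $q=C_*(\infty)$. The lags $\tau\le2\ell$ contribute to $\rho_*$ the Lebesgue measure on $[C_*(2\ell),1]$. For $\tau\ge2\ell$, Proposition \ref{fdt} and $R\ge0$ give
$$C(\tau)\le\frac1{\ell^2}\int_0^\ell\!\!\int_0^\ell C(\tau-\ell+s-t)\,ds\,dt+K\ell\sqrt{1-\eta}\le\frac1{\ell^2}\int_0^\ell\!\!\int_0^\ell C(s-t)\,ds\,dt+K\ell\sqrt{1-\eta}.$$
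The second inequality holds because $C$ is non-negative definite. The right side tends to $q$ as $\eta\uparrow1$ and then $\ell\to\infty$. This proves (i), and (a) follows.

For (b), set $W_\eta(y)=\xi''(C(\tau(y)))$ for $y<\bchi$, and $W(y)=\xi''(\Phi^{-1}(y))$ for $y<\Phi(q_0)$. Extend both by zero. We claim that
\begin{equation}\label{W}
\int_0^yW_\eta\to\int_0^yW\qquad\text{for }0<y<\Phi(q_0).
\end{equation}
For $y<1-q$ this follows from local uniform convergence. For $1-q\le y<\Phi(q_0)$ we have $q=q_1$, and $W(y)=y^{-2}$ on this range, so
\begin{equation}\label{Wint}
\int_0^yW=\mu_*-1/y .
\end{equation}
The lower bound in \eqref{W} is then \eqref{ineq}. The upper bound follows from (a) and \eqref{rearr} with $v=W(y)$.

Thus $W_\eta\to W$ weakly in $L^2(dy)$. The $L^2$ norms converge by (a), so the convergence is strong. Hence $\Phi(C(\tau(y)))\to y$ in measure, which proves (b).

For (c), let $1-q_1<z<\Phi(q_0)$ and $\tau=\tau(z)$. By \eqref{int}, \eqref{W} and \eqref{Wint},
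\begin{equation}\label{ultra}
\int_0^{\tau}\Sigma(v)[\chi(\tau)-\chi(\tau-v)]\,dv\le1-\mu z+z\int_0^zW_\eta\longrightarrow0 .
\end{equation}
Suppose that $\tau(y')/\tau(y)$ stays bounded along a subsequence. Divide $[y,y']$ into sufficiently many equal parts, of length $\delta$. Along a further subsequence, one fixed part $[z-\delta,z]$ satisfies $\tau(z)\le2\tau(z-\delta)$. For $v\in[\tau(z-\delta),\tau(z)]$ we then have $\chi(\tau)-\chi(\tau-v)\ge\delta$. So the left side of \eqref{ultra} is at least $\eta\,\xi''(0)\delta^2$, a contradiction.\hfill$\Box$

\pf{Proposition \ref{converse}} Relations \eqref{ineq} and \eqref{rearr} hold for any mixture. So $\mu$ converges to some $\mu_*$, and the limit satisfies (iii) and the identity $\mu_*=1/\bchi+\int\xi''d\rho$. With the notation of \eqref{kkt}, set
$$\mathcal A(c)=\frac1{\hat x(c)}+\int_c^1\xi''x .$$
Then $\mathcal A(0)=\mu_*$. Taking $y=\hat x(c)$ and $v=\xi''(c)$ in (iii) gives $\mathcal A(c)\ge\mu_*$.

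Now $\mathcal A'=-xF'$, and the optimality criterion forces $F=0$ on the support of the Parisi measure. Integrating by parts gives $\mathcal A(c)-\mu_*=-x(c)F(c)$. Thus $F\le0$ wherever $x>0$.

Suppose that $(a,b)$ is a gap in the support. Both endpoints maximize $\int_0^cF$, so $\int_a^bF=0$, and hence $F=0$ on $(a,b)$. There $\xi''=\hat x^{-2}$, with $\hat x$ affine and non-constant. This is impossible for a polynomial.\hfill$\Box$

\section{Existence of Steady States}\label{sec-ex}

In this section $\eta<1$ is fixed, and constants may depend on it. We first solve the equations with a finite memory. We then use $\eta<1$ to show that no response escapes to infinite lags when the cutoff is removed.

\subsection{Finite Memory}

\begin{lem}\label{cutoff}
For every $\Theta<\infty$ there is a steady state of the equations in which $\Sigma$ is replaced by $\Sigma\one_{[0,\Theta]}$.
\end{lem}

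\pf{Lemma \ref{cutoff}} Let $\mathcal C$ be the set of continuous non-negative definite functions $C:\R\to[0,1]$ with $C(0)=1$. It is closed and convex for local uniform convergence. Given $C\in\mathcal C$, let $\Gamma$ solve
$$\Gamma'(\tau)=\eta\int_0^{\tau\wedge\Theta}\xi''(C(v))\Gamma(v)\Gamma(\tau-v)\,dv,\qquad\Gamma(0)=1 .$$
The expansion in non-crossing pairings of \cite{GM} gives a unique solution, with $1\le\Gamma(\tau)\le e^{2\tau\sqrt{\xi''(1)}}$. The function $R_\mu=e^{-\mu\tau}\Gamma$ solves the truncated form of \eqref{ssR}.

Let $S(s)=\eta\int_0^\Theta\xi''(C)\Gamma e^{-sv}dv$. This function is decreasing, and Lipschitz on $\R_+$ uniformly in $C$. If $\mu_c$ is the root of $s=S(s)$, then $\int R_s=1/(s-S(s))$ for $s>\mu_c$. Therefore
\begin{equation}\label{lap}
\frac{c_\Theta}{s-\mu_c}\le\int_0^\infty R_s\le\frac1{s-\mu_c}
\end{equation}
for some $c_\Theta>0$ that does not depend on $C$. Taking $s=2\mu-\mu_c$ and applying the Cauchy--Schwarz inequality gives $\|R_\mu\|_2^2\ge c_\Theta^2/(2(\mu-\mu_c))$.

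Let $\mathcal T_\mu C$ be the right side of \eqref{ssC} with $R=R_\mu$. The value $\mathcal T_\mu C(0)$ is continuous in $\mu$, and it decreases strictly from $\infty$ to $0$ on $(\mu_c,\infty)$. Let $\mu(C)$ be the point where it equals $1$, and set $\mathcal TC=\mathcal T_{\mu(C)}C\in\mathcal C$.

Since $2\|R_{\mu(C)}\|_2^2\le1$, we have $\mu(C)\ge\mu_c+c_\Theta^2$. Also $\mu(C)\le K$, by the upper bound on $\Gamma$. By \eqref{lap}, the functions $R_{\mu(C)}$ have a uniformly bounded exponential moment. Together with the uniqueness of $\mu(C)$, this shows that $\mathcal T$ is continuous. Differentiating as in \eqref{diffC} shows that its image is uniformly Lipschitz. The Schauder--Tychonoff theorem provides a fixed point.\hfill$\Box$

\medskip
Let $(R_j,C_j,\mu_j)$ be such solutions, with $\Theta_j\to\infty$. By Lemma \ref{apriori}, we may assume that they converge locally uniformly to some $(R,C,\mu)$. The limit solves \eqref{ssR}, and $R$ is integrable by Fatou's lemma. It remains to show that $R_j\to R$ in $L^1$.

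\subsection{Stability of the Remote Past}

For a bounded function $k$, write $S_ku=R*(k\cdot(R*u))$, where $R$ is the limiting response, extended by zero to negative times.

\begin{lem}\label{stab}
For every $\epsilon>0$ and $\Lambda<\infty$ there is $L<\infty$ with the following property. For all large $j$ there is a function $Y_j:\R\to[-1,1]$ such that $\int_0^\infty(C_j-Y_j)^2\le L$, and such that for every interval $I$ of length $\Lambda$,
$$\|\one_IS_{\xi''(Y_j)}\one_I\|_{L^2\to L^2}\le1+\epsilon .$$
\end{lem}

\pf{Lemma \ref{stab}} Fix $j$. Let $z$ be a stationary centered Gaussian process with covariance $\xi'(C_j)+h^2$, and let $b$ be an independent two-sided Brownian motion. By \eqref{ssC}, the process
$$x(t)=\int_{-\infty}^tR_j(t-u)\,[z(u)\,du+\sqrt2\,db(u)]$$
has covariance $C_j$. Let $P_\theta$ be the orthogonal projection onto the closed span of the values of $z$ and the increments of $b$ up to time $\theta$. Define
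$$Q^j_\theta(s,t)=\langle P_\theta x(s),P_\theta x(t)\rangle,\qquad D^j_\theta(s,t)=C_j(s-t)-Q^j_\theta(s,t).$$
Below, $\succeq$ denotes the order of non-negative definite kernels.

The map $z(t)\mapsto h\oplus\bigoplus_p\sqrt p\,\gamma_px(t)^{\otimes(p-1)}$ extends to an isometry. It sends the span of $\{z(u):u\le\theta\}$ into the range of $1\oplus\bigoplus_pP_\theta^{\otimes(p-1)}$. Hence the covariance of $(1-P_\theta)z$ dominates $\xi'(C_j)-\xi'(Q^j_\theta)$. By the Schur product theorem, the latter dominates $\xi''(Q^j_\theta)D^j_\theta$. It follows that
\begin{equation}\label{D}
\begin{aligned}
D^j_\theta(s,t)\succeq{}&2\int_\theta^\infty R_j(s-u)R_j(t-u)\,du\\
&+\int_\theta^\infty\!\!\int_\theta^\infty R_j(s-u)R_j(t-v)\,[\xi''(Q^j_\theta)D^j_\theta](u,v)\,du\,dv .
\end{aligned}
\end{equation}
For fixed $s$ and $t$, these integrals involve only bounded lags.

The kernels $Q^j_\theta(s,t)=Q^j_0(s-\theta,t-\theta)$ are equicontinuous. Passing to a subsequence, we may assume that they converge locally uniformly as $j\to\infty$. As $\theta\to-\infty$, the limits decrease in the order $\succeq$ to a stationary kernel $Q(s-t)$. Put $D=C-Q$. Taking these two limits in \eqref{D} gives
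$$\nu_D\ge|\hR|^2\big(2\lambda+\nu_{\xi''(Q)}*\nu_D\big).$$
The density $d$ of the absolutely continuous part of $\nu_D$ is therefore positive, and $d\ge|\hR|^2(\nu_{\xi''(Q)}*d)$. By the Schur test with the function $d/|\hR|$, the operator $u\mapsto|\hR|\,(\nu_{\xi''(Q)}*(|\hR|u))$ has norm at most $1$ on $L^2$. Consequently,
\begin{equation}\label{schur}
\|S_k\|_{L^2\to L^2}\le1\quad\text{whenever }k(\tau)=\int e^{i\omega\tau}\kappa(d\omega)\text{ with }|\kappa|\le\nu_{\xi''(Q)} .
\end{equation}

Now let $Y_{j,L}$ be the covariance of the stationary process $P_{t-L}x(t)$. For $\tau\ge0$ it equals $Q^j_{-L}(\tau,0)$. Thus $Y_{j,L}\to Q$ locally uniformly, as $j\to\infty$ and then $L\to\infty$. The function $e(\tau)=\|P_0x(\tau)\|^2$ is non-increasing with values in $[0,1]$, and
$$|C_j(\tau)-Y_{j,L}(\tau)|^2=|\langle(P_0-P_{-L})x(\tau),x(0)\rangle|^2\le e(\tau)-e(\tau+L).$$
The integral of the right side over $\tau\ge0$ is at most $L$.

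Suppose that the operator bound failed for every choice of $L$. We could then find $L_n,j_n\to\infty$ such that $Y_n=Y_{j_n,L_n}\to Q$ locally uniformly, and intervals $\tau_n+[0,\Lambda]$ on which the bound fails. By L\'evy's continuity theorem, $\nu_{\xi''(Y_n)}\to\nu_{\xi''(Q)}$ weakly. So a subsequence of $e^{i\omega\tau_n}\nu_{\xi''(Y_n)}$ converges weakly to a measure $\kappa$ as in \eqref{schur}, and $\xi''(Y_n(\tau_n+\cdot))\to k$ locally uniformly. Since $R$ vanishes at negative times, $\one_IS_k\one_I$ depends only on the values of $k$ on $I$. This contradicts \eqref{schur}.\hfill$\Box$

\subsection{Removing the Cutoff}

\begin{lem}\label{resolvent}
There is $K$ such that the following holds for all large $j$ and all $t<\infty$. If $u,f\in L^1[0,t]$ satisfy $u=\eta R*R*(\xi''(C_j)u)+f$ on $[0,t]$, then $\|u\|_1\le K\|f\|_1$.
\end{lem}

\pf{Lemma \ref{resolvent}} For a length $\Lambda_0$ and an integer $M$, put $\Lambda_1=2M\Lambda_0$ and
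$$\tn u=\int_\R\|u\one_{[\tau,\tau+\Lambda_1]}\|_2\,d\tau .$$
This norm is translation invariant and dominates a multiple of $\|u\|_1$. By the bound on $R(\tau)$ in Lemma \ref{apriori}, $\tn R<\infty$. Cutting a window into $M$ equal pieces and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{blocks}
\int_\R\|u\one_{[\tau-2\Lambda_0,\tau]}\|_2\,d\tau\le M^{-1/2}\tn u .
\end{equation}

Apply Lemma \ref{stab} with $\Lambda=\Lambda_1+2\Lambda_0$, and write $S=S_{\xi''(Y_j)}$. Let $\epsilon_0=\int_{\Lambda_0}^\infty R$. Replacing $R$ by $R\one_{[0,\Lambda_0]}$ changes $S$ by at most $K\epsilon_0$, in operator norm, both for $\tn\cdot$ and for $\|\cdot\|_2$. On $[\tau,\tau+\Lambda_1]$, the output of the truncated operator depends only on the input on $[\tau-2\Lambda_0,\tau+\Lambda_1]$. With \eqref{blocks}, we get
$$\tn{Su}\le\big[(1+\epsilon+K\epsilon_0)(1+M^{-1/2})+K\epsilon_0\big]\tn u .$$
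Fix $\epsilon$, $\Lambda_0$ and $M$ so that the bracket is at most $\eta^{-1/2}$. Constants may now depend on these parameters and on $L$.

Put $V=\xi''(C_j)-\xi''(Y_j)$, so that $\|V\|_{L^2(\R_+)}\le K$, and put $w=R*(\xi''(C_j)u)$. On $[0,t]$,
$$u=\eta R*w+f,\qquad w=\eta Sw+\eta S_Vw+f_1,$$
where $f_1=R*(\xi''(C_j)f)$ satisfies $\tn{f_1}\le K\|f\|_1$. For any $V'$ and $w'$ we have
$$\tn{S_{V'}w'}\le\tn R\,\|V'\|_2\|R\|_2\|w'\|_1\le K\|V'\|_2\tn{w'}.$$

Given $\delta>0$, split $[0,t]$ at points $0=t_0<\dots<t_k=t$, with $k\le1+K/\delta^2$, so that $V$ has $L^2$ norm at most $\delta$ on each piece. Let $a_i=\tn{w\one_{[0,t_i]}}$, which is finite. By causality,
$$a_i\le(\sqrt\eta+K\delta)\,a_i+Ka_{i-1}+K\|f\|_1 .$$
Choose $\delta$ so that $\sqrt\eta+K\delta<1$. Induction on $i$ gives $a_k\le K\|f\|_1$, and the lemma follows.\hfill$\Box$

\pf{Theorem \ref{exist}} Let $\Delta=R_j-R$, let $k_j=\xi''(C_j)$, and let $\Sigma_j$ be the truncated kernel. The two response equations give
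\begin{equation}\label{dyson}
\Delta=R*R_j*[(\mu-\mu_j)\delta_0+\Sigma_j-\Sigma].
\end{equation}
On $[0,\Theta_j]$ we have $\Sigma_j-\Sigma=\eta k_j\Delta+\eta(k_j-\xi''(C))R$. The last term tends to $0$ in $L^1(\R_+)$ by dominated convergence. Hence, on $[0,\Theta_j]$,
$$\Delta=\eta R*R*(k_j\Delta)+\eta R*\Delta*(k_j\Delta)+f_j,\qquad\|f_j\|_1\to0 .$$
By Lemma \ref{resolvent}, the continuous function $a(t)=\int_0^t|\Delta|$ satisfies $a\le K(a^2+\|f_j\|_1)$ on $[0,\Theta_j]$. Since $a(0)=0$, it follows that $a(\Theta_j)\to0$.

Therefore $\Sigma_j\to\Sigma$ in $L^1(\R_+)$. As $\|R_j\|_1\le\varphi(0)$, identity \eqref{dyson} shows that $R_j\to R$ in $L^1(\R_+)$. The $R_j$ are uniformly bounded, so they also converge in $L^2$. We may thus pass to the limit in \eqref{ssC}.\hfill$\Box$

\section{The Quench}\label{sec-q}

We return to \eqref{eqR}--\eqref{eqmu} and use the following results of \cite[Proposition 2.2 and Theorem 2.3]{Z}, and of \cite{BDG2,DGM} when $h=0$. Fix an integer $k\ge m$, and set
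$$f_L(r)=L(r-1)^2+\frac{r^{2k}}{4k},\qquad U({\bf x})=Nf_L(|{\bf x}|^2/N)-H({\bf x})-h\sum_ix^i .$$
Let $d{\bf x}_t=-\nabla U({\bf x}_t)dt+\sqrt2\,d{\bf B}_t$, with ${\bf x}_0$ standard Gaussian and independent of $H$ and ${\bf B}$. As $N\to\infty$ and then $L\to\infty$, for $t\le s$,
\begin{equation}\label{limit}
\frac1N\E\,{\bf x}_s\cdot{\bf x}_t\to C(s,t),\qquad\frac1{\sqrt2N}\E\,{\bf x}_s\cdot{\bf B}_t\to\int_0^tR(s,u)\,du .
\end{equation}
The limit is the unique solution of \eqref{eqR}--\eqref{eqmu}. It has $R\ge0$, and $C$ is a non-negative definite kernel with values in $[0,1]$.

Write $\chi(s,t)=\int_t^sR(s,u)du$. We shall use the identity
\begin{equation}\label{Cint}
\begin{aligned}
C(s,t)={}&R(s,0)R(t,0)+2\int_0^{s\wedge t}R(s,u)R(t,u)\,du\\
&+\int_0^s\!\!\int_0^tR(s,u)R(t,v)[\xi'(C(u,v))+h^2]\,dv\,du .
\end{aligned}
\end{equation}
To verify it, regard $\mu$, $R$, $\Sigma$ and $\xi'(C)$ as given. Both sides then solve the linear equation \eqref{eqC} for $s>t$ and equal $1$ at the origin. For both, the derivative along the diagonal is $2$ plus twice the right side of \eqref{eqC}. Gronwall's lemma shows that they coincide.

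\subsection{Entropy Production}

The next lemma is a form of the bound of Cugliandolo, Dean and Kurchan \cite{CDK}.

\begin{lem}\label{entropy}
There is a bounded non-increasing function $\mathfrak h$ such that, for $t_1\le t_2\le s$,
$$\Big|C(s,t_2)-C(s,t_1)-\int_{t_1}^{t_2}R(s,u)\,du\Big|^2\le(t_2-t_1)\,(\mathfrak h(t_1)-\mathfrak h(t_2)).$$
\end{lem}

\pf{Lemma \ref{entropy}} Condition on $H$. Let $\mathcal H(t)$ be the relative entropy of the law of ${\bf x}_t$ with respect to $\mathcal Z^{-1}e^{-U}d{\bf x}$. By the Markov property, $\mathcal H(t)$ is also the relative entropy of the law of $({\bf x}_u)_{t\le u\le s}$ with respect to the stationary path law.

Put $\Delta{\bf x}={\bf x}_{t_2}-{\bf x}_{t_1}$ and $\Delta{\bf B}={\bf B}_{t_2}-{\bf B}_{t_1}$, and let
$${\bf W}=\Delta{\bf B}-\sqrt2\,\Delta{\bf x}=\frac1{\sqrt2}\Big(-\Delta{\bf x}+\int_{t_1}^{t_2}\nabla U({\bf x}_u)\,du\Big).$$
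The stationary diffusion is reversible, and ${\bf W}$ is an increment of the Brownian motion driving its time reversal. Under the stationary law, ${\bf W}$ is therefore $N(0,(t_2-t_1)I)$ and independent of $\mathcal G=\sigma({\bf x}_u:t_2\le u\le s)$.

A law with mean ${\bf a}$ has relative entropy at least $|{\bf a}|^2/2\sigma^2$ with respect to $N(0,\sigma^2I)$. By the chain rule for relative entropy,
$$\E\big|\E[{\bf W}|\mathcal G]\big|^2\le2(t_2-t_1)(\mathcal H(t_1)-\mathcal H(t_2)).$$
Since ${\bf x}_s$ is $\mathcal G$-measurable, averaging over $H$ and using the Cauchy--Schwarz inequality gives
$$\big|\E\,{\bf x}_s\cdot(\Delta{\bf x}-\Delta{\bf B}/\sqrt2)\big|^2\le(t_2-t_1)\,\E|{\bf x}_s|^2\;\E[\mathcal H(t_1)-\mathcal H(t_2)].$$

We have $\E\log\mathcal Z\le\log\E\mathcal Z\le KN$ uniformly in $L$, and $N^{-1}\E U({\bf x}_0)\to f_L(1)=1/4k$. Hence $\limsup_NN^{-1}\E\mathcal H(0)\le K$. By Helly's theorem, the non-increasing functions $N^{-1}\E\mathcal H$ converge pointwise along subsequences, first in $N$ and then in $L$. The lemma follows from \eqref{limit}.\hfill$\Box$

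\subsection{The Plateau}

From now on we assume the hypotheses of Theorem \ref{quench}. Let $\rho$ be the limit of $\rho_t$ and let $\bchi$ be its mass. By \eqref{eqmu}, $\mu(t)$ converges to $\mu=1+\int(\psi+h^2)d\rho$.

Identity \eqref{Cint} gives $R(t,0)=C(t,0)\to0$. Positivity in \eqref{eqR} gives $R(u,0)>0$ and $R(t,0)\ge R(t,u)R(u,0)$. Hence, for every fixed $T$,
\begin{equation}\label{early}
\int_0^TR(t,u)\,du\to0\quad\text{and}\quad\chi(t,T)\to\bchi\qquad\text{as }t\to\infty .
\end{equation}

\begin{prop}\label{cond1}
The pair $(\rho,\mu)$ satisfies condition {\rm(i)} of Proposition \ref{comp}.
\end{prop}

\pf{Proposition \ref{cond1}} Since $\chi(t,0)$ is bounded, $C$ is Lipschitz by \eqref{eqC}. So the translates $(C,R)(t+\cdot,t+\cdot)$ have local uniform limit points as $t\to\infty$, the convergence of $R$ following from that of $C$ by \eqref{eqR}. By Lemma \ref{entropy}, every limit point satisfies $C=1-\chi$.

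With this substitution, \eqref{eqR} becomes a closed autonomous equation for $R$. By Gronwall's lemma in the lag $s-t$, it has at most one solution that is bounded at bounded lags. Hence the translates converge to a time translation invariant pair $(C_*,R_*)$, to which Lemma \ref{plateau} applies. Let $q=C_*(\infty)$.

Bounded lags contribute the Lebesgue measure on $(q,1]$ to $\rho$. In view of \eqref{early}, it remains to show that $\limsup C(t,u)\le q$ as $u\to\infty$ and $t-u\to\infty$.

We use the overlap of two copies whose noises separate at time $\theta$, as in \cite{BBM}. Define $Q_\theta$ by equation \eqref{Cint}, with $Q_\theta$ in place of $C$ on both sides and with the single integral stopped at $s\wedge t\wedge\theta$. Picard iteration from $0$ increases to a non-negative definite solution with $0\le Q_\theta\le C$. By Gronwall's lemma, $Q_\theta(s,t)=C(s,t)$ when $s\wedge t\le\theta$.

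For $t>\theta$, differentiate along the diagonal and subtract \eqref{eqmu}. With $Q=Q_\theta$, this gives
\begin{equation}\label{Qdiag}
\frac12\frac d{dt}Q(t,t)=\mu(t)(1-Q(t,t))-1-\int_0^t\big[\xi''(C)(C-Q)+\xi'(C)-\xi'(Q)\big](t,u)\,R(t,u)\,du ,
\end{equation}
and the integrand is non-negative.

Fix $\delta\in(0,1-q)$, and choose $\ell_0$ with $C_*(\ell_0)<q+\delta$. By Lemma \ref{plateau}, $(1-c)(g(c)-\mu)$ is bounded below on $[q+\delta,1]$ by some $\kappa>0$; its value at $c=1$ is $1$ by continuity. For small $v>0$, consider the line $c(t)=1+v-v(t-\theta)$.

Suppose that $Q(t,t)$ first meets this line at a time $t$ with $c=c(t)\ge q+\delta$. For $u\in[t-\ell_0,t]$ we then have $Q(t,u)\le\sqrt{Q(t,t)Q(u,u)}\le c+v\ell_0$. Keep only these $u$ in \eqref{Qdiag}, and use the convergence to $(C_*,-C_*')$. The integral is at least
$$\int_c^1[\xi''(s)(s-c)+\xi'(s)-\xi'(c)]\,ds-Kv\ell_0-o(1)=(1-c)(\xi'(1)-\xi'(c))-Kv\ell_0-o(1),$$
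where $o(1)\to0$ as $\theta\to\infty$. So the right side of \eqref{Qdiag} is at most $-\kappa+Kv\ell_0+o(1)$. This is less than $-v/2$ for small $v$ and large $\theta$, which is impossible at a first contact.

Hence there is $\ell_1$ such that $Q_{t-\ell_1}(t,t)\le q+\delta$ for all large $t$. Let $u+\ell\le t-\ell_1$. By Lemma \ref{entropy}, and by the Cauchy--Schwarz inequality for the kernel $Q_{t-\ell_1}$,
$$C(t,u)\le\frac1\ell\int_u^{u+\ell}C(t,s)\,ds+o(1)\le\Big[\frac{q+\delta}{\ell^2}\int_u^{u+\ell}\!\!\int_u^{u+\ell}C(s,s')\,ds\,ds'\Big]^{1/2}+o(1)$$
as $u\to\infty$. Letting $\ell\to\infty$ and then $\delta\to0$ proves the claim.\hfill$\Box$

\subsection{Identifying the Limit}

\pf{Theorem \ref{quench}} We verify conditions (ii)--(iv) of Proposition \ref{comp}. Integrating \eqref{eqR} gives
\begin{equation}\label{chi}
\partial_t\chi(t,u)=1-\mu(t)\chi(t,u)+\int_u^t\Sigma(t,s)\chi(s,u)\,ds .
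\end{equation}
For $u=0$, the right side converges, by \eqref{early}, to $1-\mu\bchi+\bchi\int\xi''d\rho$. This limit must vanish, because $\chi(t,0)$ converges. Together with the formula for $\mu$, this gives (ii).

Let $y<\bchi$. By \eqref{early}, for every $u$ there is a first time $t$ at which $\chi(t,u)=y$. At this time the left side of \eqref{chi} is non-negative, and $\chi(s,u)\le y$ for $s\le t$. Therefore
$$\mu(t)\le\frac1y+\int_u^t\Sigma(t,s)\,ds\le\frac1y+vy+\int(\xi''-v)_+d\rho_t .$$
Letting $u\to\infty$ gives (iii).

For (iv), let $c=\liminf_{s,t\to\infty}C(s,t)$. Then $c\ge\bchi^2[\xi'(c)+h^2]$ by \eqref{Cint} and \eqref{early}.

Finally, suppose that $\bchi>\varphi(0)$, and choose $z$ with $1/\bchi<z<\sqrt{\xi''(0)}$. Define $y_0(t)=R(t,0)$ and $y_{k+1}(t)=\int_0^tR(t,u)y_k(u)du$. Iterating \eqref{Cint} with $\xi'(C)\ge\xi''(0)C$ gives $\sum_k\xi''(0)^ky_k(t)^2\le1$. So $f=\sum_kz^ky_k$ is bounded, continuous and positive, and
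$$f(t)\ge z\int_0^tR(t,u)f(u)\,du .$$
For large $t$ we have $z\chi(t,0)>1$, so $f(t)>\min_{[0,t]}f$. Hence $\inf f>0$. By \eqref{early}, $\liminf f\ge z\bchi\liminf f$, which is impossible. This proves (iv).

Proposition \ref{comp} now gives $\rho=\rho_P$.\hfill$\Box$

\end{document}
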